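\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{On the Grothendieck--Serre problem for $\cR$-equivalence\\ in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be an unramified regular local ring, $K$ its fraction field and $G$ a reductive
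$R$-group scheme. We prove that the map $G(R)/\cR\to G(K)/\cR$ between the groups of
$\cR$-equivalence classes is an isomorphism. No isotropy is assumed, and $R$ may have
equal or mixed characteristic.

The same is proved for semi-local domains which are geometrically regular over a Dedekind
domain, in particular for all discrete valuation rings. This settles the comparison problem of
Gille and Stavrova for these rings, and carries the purity theorem for $K_1$ of an Azumaya algebra
over to arbitrary reductive groups.
\end{abstract}

\section{Introduction}
Let $R$ be a regular local ring with fraction field $K$, and let $G$ be a reductive $R$-group scheme.
The Grothendieck--Serre conjecture predicts that a $G$-torsor with a $K$-point has an $R$-point.
The next question is how the $R$-points sit among the $K$-points. Gille and Stavrova \cite{GS}
extended Manin's $\cR$-equivalence to group schemes over semi-local rings and took up the
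problem of deciding whether
\begin{equation}\label{map}
G(R)/\cR\longrightarrow G(K)/\cR
\end{equation}
is an isomorphism. Surjectivity says that a rational point can be joined to an integral one by a rational curve.
Injectivity says that two integral points joined by a curve over $K$ are joined by a curve over $R$.
We prove both statements for every $G$ and every unramified $R$.

The method comes from Panin's paper \cite{P} on $SL_{1,D}$, which builds on \cite{PS}.
There one uses Popescu's theorem and a presentation lemma of \v{C}esnavi\v{c}ius to get a relative curve
with a diagonal section. Near the diagonal the two pull-backs of the coefficients agree, and this
yields purity for $K_1(-,D)$. We work on a curve of the same kind. For a general group there is no push-forward
as in $K$-theory, and we replace it by a factorization of elements of $G$ on the curve.
As in the work of Gillet and Levine \cite{GLe} on Gersten's conjecture, this reduces the problem to a
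semi-local Dedekind domain $V$.

In mixed characteristic the Dedekind case needs a further idea. We deform a uniformizer $\pi$ to
$\pi+u$ over $V[[u]]$, and with it a regular model of the given rational curve in a toroidal
compactification of $G$. There is no obstruction, because the logarithmic tangent bundle is globally generated.
The deformed curve has a smooth source over the generic point of the closed fibre of $V[[u]]$,
and the first step brings us back from that point to $V$.
Deformations of rational curves were used to study specialization of $\cR$-equivalence
by Koll\'ar \cite{K}, over henselian rings. Here $V$ is not henselian.

Here is the earlier work known to us. It does not cover general anisotropic groups, even when $R$ contains a field.

\smallskip $\bullet$ For tori the map \eqref{map} is an isomorphism by \cite{GS}. This rests on the flasque resolutions of
Colliot-Th\'el\`ene and Sansuc \cite{CTS}.

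\smallskip $\bullet$ For $G=SL_{1,D}$ one has $G(K)/\cR=SK_1(D_K)$, and the problem is a part of Gersten's conjecture for $K_1(-,D)$.
See \cite{PS} for equal characteristic and \cite{P} for purity in mixed characteristic.

\smallskip $\bullet$ For rings containing a field and groups satisfying isotropy hypotheses, the problem is treated in \cite{GS}
by means of non-stable $K_1$-functors.

\smallskip $\bullet$ Specialization maps $G(K)/\cR\to G(k)/\cR$ to the residue field $k$ are constructed in
\cite{Gi} for discrete valuation rings and in \cite{GS} for regular rings containing a field.

\smallskip $\bullet$ The Grothendieck--Serre conjecture itself is proved in \cite{FP}, \cite{P2} for rings containing a field.
For unramified rings it is proved in \cite{GL} for constant groups, in \cite{CF} for totally isotropic groups, and
in \cite{Liu} in general. It is an input to our proof.

\smallskip
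We do not settle the problem for regular local rings which are not geometrically regular over a Dedekind domain.

\section{Agreements}\label{agreements}
For a ring $B$ we write $B\la t\ra$ for the localization of $B[t]$ at the polynomials $P$ with $P(0),P(1)\in B^\times$.
If $B$ is semi-local, this is the semi-local ring of $\Aff^1_B$ at the closed points of the sections $t=0$ and $t=1$.

Let $G$ be a $B$-group scheme. An element $\alpha\in G(B\la t\ra)$ is called a \emph{path}; it \emph{joins}
$\alpha(0)$ and $\alpha(1)$. The elements joined to $1$ form a normal subgroup $\cR G(B)$ of $G(B)$.
We put $G(B)/\cR=G(B)/\cR G(B)$ and write $a\sim b$ for equality in this group.

The letter $V$ denotes a semi-local Dedekind domain or a field.
A Noetherian $V$-algebra is \emph{geometrically regular} if it is flat with geometrically regular fibres.
By Popescu's theorem \cite[07GC]{SP} it is then a filtered colimit of smooth $V$-algebras.
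A \emph{geometric} $V$-algebra is the semi-local ring of an irreducible smooth affine $V$-scheme at finitely many points.
A regular local ring is \emph{unramified} if it is geometrically regular over a prime field or over some $\mathbb Z_{(p)}$.

Let $R$ be a semi-local domain, geometrically regular over $V$. An element $h\in R$ is \emph{primitive} if,
for each maximal ideal $\fm$ of $R$, its image in the regular local ring $R_\fm/(\fm\cap V)R_\fm$ is non-zero.
We write $R_\eta$ for the localization of $R$ at the primitive elements.
It is the semi-localization at finitely many primes of height at most one, hence a semi-local Dedekind domain or a field.
If $V$ is a field, then $R_\eta$ is the fraction field of $R$.

A reductive group scheme $G$ over a normal Noetherian domain is split by a finite \'etale cover. So it is the twist
of a split pinned $\mathbb Z$-group $G_0$ by a torsor $Q$ under the smooth affine group
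$$H=G_0^{ad}\rtimes\Gamma,$$
where $\Gamma$ is a finite group of pinned automorphisms. We keep the notation $G_0,\Gamma,H,Q$ throughout.

\section{Main results}
\begin{thm}\label{thm1}
Let $R$ be an unramified regular local ring, $K$ its fraction field and $G$ a reductive $R$-group scheme.
Then $G(R)/\cR\to G(K)/\cR$ is an isomorphism.
\end{thm}

This is a special case of the next theorem.

\begin{thm}\label{thm2}
Let $R$ be a semi-local domain which is geometrically regular over a Dedekind domain or over a field.
Let $K$ be its fraction field and $G$ a reductive $R$-group scheme. Then
$$G(K)=\cR G(K)\cdot G(R)\qquad\text{and}\qquad G(R)\cap\cR G(K)=\cR G(R).$$
In other words, $G(R)/\cR\to G(K)/\cR$ is an isomorphism.
\end{thm}

\begin{cor}\label{cor1}
Let $R$ be any regular local ring, possibly ramified, with fraction field $K$ and residue field $k$.
Let $G$ be a reductive $R$-group scheme. There is a canonical homomorphism $G(K)/\cR\to G(k)/\cR$
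whose composite with $G(R)/\cR\to G(K)/\cR$ is the reduction map.
\end{cor}

\begin{cor}\label{cor2}
Let $R$ and $K$ be as in Theorem \ref{thm2}, with $2\in R^\times$. Let $q$ be a non-degenerate quadratic form
over $R$ of even rank at least $4$, and let $\mu\in K^\times$ satisfy $\mu q_K\cong q_K$.
Then there is $\nu\in R^\times$ with $\nu q\cong q$ such that $\mu/\nu$ is a product of a square and of norms
from finite extensions of $K$ over which $q$ is hyperbolic.
\end{cor}

\begin{rem}
Merkurjev \cite{M} showed that the multiplier identifies $PGO^+(q)(K)/\cR$ with the group of similarity factors of $q_K$
modulo squares and such norms. Now $\mu$ is the multiplier of a proper similitude, and every $R$-point of
$PGO^+(q)$ lifts to a similitude of $q$ since $\mathrm{Pic}(R)=0$. So Corollary \ref{cor2} is the first equality of
Theorem \ref{thm2} for $G=PGO^+(q)$.
\end{rem}

\section{Presentation, triviality and compactification theorems}
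We use three known results. The first is a variant of the presentation lemma \cite[Proposition 4.1]{C}.

\begin{thm}[{\cite[Proposition 2.3]{CF}}]\label{pres}
Let $X$ be a smooth affine $V$-scheme of pure relative dimension $d>0$, and let $x_1,\dots,x_n\in X$.
Let $Y\subset X$ be a closed subset containing no irreducible component of a fibre of $X$ over $V$.
Then there are an affine open $X^\circ\subset X$ containing the $x_i$, an affine open $S\subset\Aff^{d-1}_V$
and a smooth $V$-morphism $q:X^\circ\to S$ such that $Y\cap X^\circ$ is quasi-finite over $S$.
\end{thm}

The second is the unramified Grothendieck--Serre conjecture \cite{FP}, \cite{P2}, \cite{Liu}.

\begin{thm}\label{GSthm}
Let $B$ be a geometric $V$-algebra and $G$ a reductive $B$-group scheme.
Every generically trivial $G$-torsor over $B$ is trivial.
\end{thm}

Since we need precisely this semi-local form, we derive it from the following two statements by means of a versal torsor.
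\begin{itemize}
\item[(A)] The theorem holds if $G$ is defined over $V$ \cite{GL}.
\item[(B)] Let $C$ be a smooth affine curve over a semi-local Noetherian ring $B$. A torsor under a reductive $C$-group,
trivial away from a $B$-finite closed subscheme, is trivial along every section of $C$ \cite{C2}.
\end{itemize}

\begin{proof}
Let $E$ be the torsor. Write $B=\cO_{X,\{x_1,\dots,x_n\}}$ with $Q$ defined over $X$.
Embed $H$ in $GL_N$ and put $M=(GL_N/H)_V$, a smooth affine $V$-scheme with irreducible fibres.
The scheme $X_1=(Q\times GL_N)/H$ is a $GL_N$-torsor over $X$, trivial over $B$.
The projection $X_1\to M$ is smooth, and the pull-back of $G$ to $X_1$ comes from $M$.
The fibre of $X_1$ over $x_i$ dominates a fibre of $M$ over $V$.

Let $V_1$ be the semi-local ring of $M$ at the generic points of these fibres. It is a Dedekind domain or a field.
The semi-local ring $B(T_1,\dots,T_{N^2})$ of $X_1$ at the generic points of the fibres over the $x_i$
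is a geometric $V_1$-algebra, and over it $G$ comes from $V_1$. By (A), $E$ is trivial over this ring.

It remains to remove the variables one at a time. If $E$ is trivial over $B(T)$, then its pull-back to $\Pro^1_B$
is trivial away from a $B$-finite divisor $Z$. Choose a monic polynomial of positive degree whose zero locus misses
$Z$ and $T=0$, and apply (B) to the complement of this zero locus.
\end{proof}

The third result concerns toroidal compactifications. For a finite \'etale $V$-algebra $V'$, let
$$\mathfrak B=\mathrm{Res}_{V'/V}[\Aff^1/\mathbf G_m].$$
A morphism from a $V$-scheme $Z$ to this stack is a line bundle on $Z_{V'}$ together with a section.

\begin{thm}\label{comp}
Let $G$ be a reductive $V$-group scheme. There are a smooth projective $V$-scheme $\overline G$ containing $G$ as an open subscheme,
a finite \'etale $V$-algebra $V'$ and an effective Cartier divisor $D\subset\overline G_{V'}$ such that
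\begin{itemize}
\item[\rm(a)] the image of $D$ in $\overline G$ is the complement of $G$;
\item[\rm(b)] the morphism $\overline G\to\mathfrak B$ defined by $D$ is smooth, and its relative tangent bundle $\mathcal T$
is generated by global sections.
\end{itemize}
\end{thm}

\begin{proof}
Let $T$ be the maximal torus of $G_0$, $W$ the Weyl group and $U^\pm$ the unipotent radicals of the two Borel subgroups.
Choose a smooth projective $W\rtimes\Gamma$-invariant fan refining the Weyl chambers \cite{CTHS}.
Let $\Sigma$ be its part lying in the negative chamber.

We use the toroidal embedding $X_\Sigma\supset G_0$; see \cite[Chapter 6]{BK} over a field and \cite{Li} over $\mathbb Z$.
It is a smooth projective $\mathbb Z$-scheme with an action of $G_0\times G_0$. The translates of
the open cell $U^-\times T_\Sigma\times U^+$ cover it, where $T_\Sigma$ is the toric scheme of $\Sigma$.
Its boundary is a union of invariant divisors $D_r$, indexed by the rays $r$ of $\Sigma$, which induce the toric divisors on the cell.
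A $\Gamma$-invariant combination of the $D_r$ is ample.

The $D_r$ define a $G_0\times G_0$-invariant morphism $X_\Sigma\to\prod_r[\Aff^1/\mathbf G_m]$.
On the cell this morphism is smooth, and its relative tangent bundle is generated by the vector fields coming
from $U^-$, $T$ and $U^+$. By translation it is smooth everywhere, and $\mathrm{Lie}(G_0\times G_0)$ generates its relative tangent bundle.

The group $H$ acts on all these data. Twist them by $Q$, and take for $\Spec V'$ the twist of the set of rays.
Then $\mathcal T$ is a quotient of $\mathrm{Lie}(G\times G)\otimes_V\cO_{\overline G}$.
\end{proof}

\section{Passing to the generic points of the fibres}
\begin{thm}\label{rel}
Let $R$ be a semi-local domain, geometrically regular over $V$, and let $G$ be a reductive $R$-group scheme. Then
\begin{itemize}
\item[\rm(1)] $G(R_h)=\cR G(R_h)\cdot G(R)$ for every primitive $h\in R$;
\item[\rm(2)] $G(R)\cap\cR G(R_\eta)=\cR G(R)$.
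\end{itemize}
In particular, $G(R)/\cR\to G(R_\eta)/\cR$ is an isomorphism.
\end{thm}

\begin{prop}\label{fact}
Let $B$ be a geometric $V$-algebra and $G$ a reductive $B$-group scheme. Let $C$ be a smooth affine $B$-curve with a section $\Delta$,
and let $\cO$ be the semi-local ring of $C$ at the closed points of $\Delta$.
Let $f\in\cO$ be non-zero on each closed fibre of $\Spec\cO\to\Spec B$.
Then there are a flat $B$-homomorphism $B\la s\ra\to\cO$ and an element $F\in B\la s\ra$ such that
\begin{itemize}
\item[\rm(a)] $\Delta^*(s)=0$, $F(1)\in B^\times$, $F\cO=f\cO$ and $B\la s\ra/(F)=\cO/(f)$;
\item[\rm(b)] $G(\cO_f)=G(B\la s\ra_F)\cdot G(\cO)$.
\end{itemize}
\end{prop}

By (a), formal gluing \cite[05ES]{SP} applies to $B\la s\ra\to\cO$ and $F$. In particular,
\begin{equation}\label{cart}
G(B\la s\ra)=G(B\la s\ra_F)\times_{G(\cO_f)}G(\cO),
\end{equation}
and this stays true after any base change in $B$.

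\begin{proof}[Reducing Theorem \ref{rel} to Proposition \ref{fact}]
We first rewrite (2). Let $\alpha\in G(R_\eta\la t\ra)$ join $1$ and $g\in G(R)$. Clearing denominators, we get
$$\alpha\in G(R[t]_P),\qquad P\in R[t],\qquad h:=P(0)P(1)\ \text{ primitive}.$$
We have to show that $g\sim1$ over $R$.

By Popescu's theorem $R$ is a filtered colimit of geometric $V$-algebras $R_\lambda$,
such that each maximal ideal of $R_\lambda$ is the preimage of a maximal ideal of $R$.
An element of $R_\lambda$ which becomes primitive in $R$ is primitive. The data in (1), and in the rewritten (2), descend to some $R_\lambda$.
So we may suppose that $R=\cO_{X,\{x_1,\dots,x_n\}}$ is geometric.
If $X$ has relative dimension zero, primitive elements are units and there is nothing to prove.

\smallskip
\emph{The curve.} In both cases we are given a primitive $h$. Shrink $X$ so that $Q$ and $h$ are defined on it,
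and so that $\{h=0\}$ contains no component of a fibre. Apply Theorem \ref{pres} to this closed subset. Put
$$C=\Spec R\times_SX^\circ .$$
This is a smooth affine $R$-curve with the diagonal section $\Delta$ and a second projection $\rho:C\to X^\circ$.
The function $\rho^*h$ has finitely many zeros on each closed fibre of $C$.

The two pull-backs of $Q$ to $C$ coincide along $\Delta$, and the scheme of isomorphisms between them is smooth and affine.
So, after replacing $C$ by an \'etale neighbourhood of $\Delta$, we may identify $\rho^*G$ with the constant group $G_C$,
by an isomorphism which is the identity along $\Delta$. Let $\cO$ be the semi-local ring of $C$ at the closed points of $\Delta$.
We get a homomorphism $\rho^*:R\to\cO$ with $\Delta^*\rho^*=\mathrm{id}$.

\smallskip
\emph{Proof of (1).} Let $g\in G(R_h)$. Apply Proposition \ref{fact} with $B=R$ and $f=\rho^*h$. We get
$$\rho^*g=\gamma\kappa,\qquad \gamma\in G(R\la s\ra_F),\quad \kappa\in G(\cO).$$
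We have $F(0)R=hR$ and $F(1)\in R^\times$. Hence $\gamma$ defines a path over $R_h$, and $\gamma(1)\in G(R)$.
Restriction to $\Delta$ gives
$$g=\gamma(0)\,\Delta^*\kappa=\bigl(\gamma(0)\gamma(1)^{-1}\bigr)\cdot\bigl(\gamma(1)\,\Delta^*\kappa\bigr)\in\cR G(R_h)\cdot G(R).$$

\smallskip
\emph{Proof of (2).} Put $B=R\la t\ra$, and let $\cO'$ be the semi-local ring of $C_B$ at the closed points of $\Delta_B$.
Extend $\rho^*$ to $R[t]\to\cO'$ by $t\mapsto t$. The closed points of $\Spec B$ lie on $t=0$ and $t=1$, so
$f=\rho^*P$ is non-zero on the closed fibres. Proposition \ref{fact} gives
$$\rho^*\alpha=\gamma\kappa,\qquad \gamma\in G(B\la s\ra_F),\quad\kappa\in G(\cO').$$
For $i=0,1$ let a subscript $i$ denote restriction to $t=i$. Note that $\cO'/(t-i)=\cO$ and $B\la s\ra/(t-i)=R\la s\ra$.

The element $\alpha(i)$ is $1$ or $g$, so it lies in $G(R)$. Thus the image of $\gamma_i$ in $G(\cO_{f_i})$,
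which is $\rho^*\alpha(i)\cdot\kappa_i^{-1}$, comes from $G(\cO)$. By \eqref{cart}, $\gamma_i$ lies in $G(R\la s\ra)$, and
$$\alpha(i)=\gamma_i(0)\cdot\Delta^*\kappa_i\quad\text{in } G(R).$$
We now have the following paths over $R$. The path $\gamma_i$ joins $\gamma_i(0)$ and $\gamma_i(1)$.
The path $\gamma|_{s=1}\in G(R\la t\ra)$ joins $\gamma_0(1)$ and $\gamma_1(1)$.
The path $\Delta^*\kappa\in G(R\la t\ra)$ joins $\Delta^*\kappa_0$ and $\Delta^*\kappa_1$. Therefore
$$1=\gamma_0(0)\,\Delta^*\kappa_0\sim\gamma_0(1)\,\Delta^*\kappa_0\sim\gamma_1(1)\,\Delta^*\kappa_1\sim\gamma_1(0)\,\Delta^*\kappa_1=g .
\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{fact}]
Assertion (b) follows from (a) by the patching argument of \cite{CTO}.
Given an element of $G(\cO_f)$, use it to glue the trivial torsors over $B\la s\ra_F$ and $\cO$.
The result is a generically trivial torsor over the geometric $V$-algebra $B\la s\ra$.
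It is trivial by Theorem \ref{GSthm}, and a trivialization is a factorization as in (b).

To prove (a), let $\delta\in\cO$ generate the ideal of $\Delta$ and put $e=f\delta^2$.

\medskip\noindent
\emph{Claim.} There are a flat $B$-homomorphism $B\la s\ra\to\cO$ with $\Delta^*(s)=0$ and an ideal $J\subset B\la s\ra$ such that
$J\cO=e\cO$, $B\la s\ra/J=\cO/(e)$ and $J+(s-1)=(1)$.

\medskip
Assume the Claim. Let $I\supset J$ be the ideal which corresponds to $f\cO/e\cO$. Then $I\cO=f\cO$ and $B\la s\ra/I=\cO/(f)$.
The element $f$ is not a zero divisor. So $I$ is invertible at the closed points of $s=0$, by faithfully flat descent.
At the closed points of $s=1$ it is the unit ideal. Since $B\la s\ra$ is semi-local, $I=(F)$, and (a) holds.

It remains to prove the Claim. We send the boundary of $\{e=0\}$ to infinity, as in \cite[Lemma 2.4]{CF}.
For a maximal ideal $\fm$ of $B$ let $c_\fm=\Delta(\fm)$.
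Shrink $C$ around $\Delta$ so that $Y=\{e=0\}$ is quasi-finite over $B$ and its fibre $Y_\fm$ over each $\fm$ is supported at $c_\fm$.
By Zariski's main theorem, $Y$ is open in a finite $B$-scheme $\overline Y$.

Let $Y'$ be the scheme-theoretic union of $\Delta$ and the $Y_\fm$. It is closed in $\overline Y$ and disjoint from
$\partial=(\overline Y\setminus Y)_{red}$. Choose functions $a,b$ on $\overline Y$ with
$$(a,b)=(\delta,1)\ \text{ on } Y',\qquad (a,b)=(1,0)\ \text{ on }\partial .$$
Each closed point of $\overline Y$ lies in $Y'$ or in $\partial$. So $s=a/b$ defines a finite morphism $\overline Y\to\Pro^1_B$.
Its fibre over $(\fm,s=1)$ is empty. Its fibre over $(\fm,s=0)$ is the reduced rational point $c_\fm$,
because $\delta$ is a uniformizer of $C_\fm$ at $c_\fm$.
Hence the preimage of $\Spec B\la s\ra$ is $\Spec\cO/(e)$. By Nakayama's lemma $\cO/(e)=B\la s\ra/J$ for an ideal $J$,
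and $J+(s-1)=(1)$.

Lift $s$ from $\cO/(e)$ to $\cO$. Since $e\in(\delta^2)$, the lift vanishes on $\Delta$ and is a uniformizer of each $C_\fm$ at $c_\fm$.
So it defines an essentially \'etale homomorphism $B\la s\ra\to\cO$.
The algebra $\cO/J\cO$ is essentially \'etale over $B\la s\ra/J$ and maps onto $\cO/(e)=B\la s\ra/J$.
The kernel of this surjection is therefore generated by an idempotent. It lies in the Jacobson radical, so it is zero.
Thus $J\cO=e\cO$, and the Claim follows.
\end{proof}

\section{The Dedekind case}
In this section $V$ is a semi-local Dedekind domain, not a field, whose fraction field $K$ has characteristic zero.
Let $\pi$ generate the Jacobson radical of $V$. Put
$$\Lambda=V[[u]],\qquad z=\pi+u .$$
The ring $\Lambda$ is a regular semi-local domain, flat over $V$. Its closed fibres over $V$ are the rings $(V/\fp)[[u]]$,
and its generic fibre is regular of characteristic zero. So $\Lambda$ is geometrically regular over $V$.
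The element $z$ is primitive, and $\Lambda/(z)$ is the product of the completions of $V$ at its maximal ideals.

\begin{thm}\label{ded}
For a reductive $V$-group scheme $G$, the map $G(V)/\cR\to G(K)/\cR$ is an isomorphism.
\end{thm}

Fix $\overline G$, $V'$ and $D$ as in Theorem \ref{comp}.

\begin{prop}\label{deform}
Let $P$ be either $\Spec V$, or a scheme obtained from $\Pro^1_V$ by finitely many blow-ups of closed points.
Let $\gamma:P\to\overline G$ be a $V$-morphism taking the generic point into $G$.
Then there are a flat projective $\Lambda$-scheme $\cP$ with $\cP\otimes_\Lambda\Lambda/(u)=P$
and a $V$-morphism $\tilde\gamma:\cP\to\overline G$ extending $\gamma$, such that
\begin{itemize}
\item[\rm(a)] in the first case $\cP=\Spec\Lambda$ and $\tilde\gamma$ maps $\Spec\Lambda_z$ into $G$;
\item[\rm(b)] in the second case $\cP\otimes_\Lambda\Lambda_z=\Pro^1_{\Lambda_z}$.
\end{itemize}
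\end{prop}

\begin{proof}[Reducing Theorem \ref{ded} to Proposition \ref{deform}]
Let $g\in G(K)$. It extends to a $V$-point of $\overline G$. By (a) there is $\tilde g\in G(\Lambda_z)$ which specializes
to $g$ under the map $\Lambda_z\to K$, $u\mapsto0$. By Theorem \ref{rel}(1) we have $\tilde g\in\cR G(\Lambda_z)\cdot G(\Lambda)$.
Putting $u=0$ gives $g\in\cR G(K)\cdot G(V)$. This proves surjectivity.

Now let $g\in G(V)$ be joined to $1$ by a path over $K$. The path is a rational map from the regular two-dimensional scheme $\Pro^1_V$
to $\overline G$. After blow-ups of closed points it becomes a morphism $\gamma:P\to\overline G$
\cite[Resolution of Surfaces, \S4]{SP}. The points $t=0$ and $t=1$ extend to sections $\sigma_0,\sigma_1\in P(V)$,
and $\gamma\sigma_0=1$, $\gamma\sigma_1=g$. Take $\cP$ and $\tilde\gamma$ as in (b).

Since $P$ is regular, it is smooth over $V$ along $\sigma_0$ and $\sigma_1$. Hence so is $\cP$ over $\Lambda$.
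As $\Lambda$ is $u$-adically complete, $\sigma_i$ lifts to $\tilde\sigma_i\in\cP(\Lambda)$.
Put $\tilde g_i=\tilde\gamma\tilde\sigma_i$. These points reduce to $1$ and $g$ modulo $u$, so they lie in $G(\Lambda)$.

The element $z$ is a unit in $\Lambda_\eta$, so $\cP$ becomes the projective line over $\Lambda_\eta$.
This ring is semi-local with infinite residue fields. We may therefore choose a coordinate on the projective line for which
both $\tilde\sigma_i$ lie in $\Aff^1(\Lambda_\eta)$. Consider the morphism
$$\Aff^1_{\Lambda_\eta}\to\overline G,\qquad t\mapsto\tilde\gamma\bigl((1-t)\tilde\sigma_0+t\tilde\sigma_1\bigr).$$
It takes the sections $t=0$ and $t=1$ into the open subscheme $G$. Hence it defines a path in $G(\Lambda_\eta\la t\ra)$
joining $\tilde g_0$ and $\tilde g_1$. By Theorem \ref{rel}(2), $\tilde g_0\sim\tilde g_1$ already over $\Lambda$.
Putting $u=0$ gives $1\sim g$ over $V$. This proves injectivity.
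\end{proof}

\begin{proof}[Proof of Proposition \ref{deform}]
Call a prime divisor \emph{vertical} if it lies over a closed point of $\Spec V$, and \emph{horizontal} otherwise.
The vertical prime divisors of $P$ are regular and cross normally, since this property is preserved by blowing up a closed point.

\medskip\noindent
\emph{Claim.} There is a flat projective $\Lambda$-scheme $\cP$ lifting $P$, of the shape stated in (a) or (b), such that each
vertical prime divisor $C\subset P$ is the reduction modulo $u$ of an effective Cartier divisor $\cC\subset\cP$ supported on $\{z=0\}$.

\medskip
We first deduce the proposition from the Claim. Put $\cP_n=\cP\otimes\Lambda/(u^{n+1})$.
The scheme $P_{V'}$ is regular, and $\gamma^*D$ is an effective Cartier divisor on it.
Each of its prime components lifts to a compatible system of effective Cartier divisors on the $(\cP_n)_{V'}$, as follows.

A vertical component is a connected component of some $C_{V'}$, because $C_{V'}$ is regular.
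We lift it to the corresponding connected component of $(\cC\cap\cP_n)_{V'}$.
A horizontal component is finite over $V$, hence semi-local. So it lies in an affine open subset of $P_{V'}$ on which it has one equation,
and we lift this equation successively.

Adding the lifts with their multiplicities, we get compatible morphisms $\cP_n\to\mathfrak B$ which extend
the composite $P\to\overline G\to\mathfrak B$. We lift them to $\overline G$ by induction on $n$, starting from $\gamma$.
The morphism $\overline G\to\mathfrak B$ is smooth, and the ideal of $\cP_n$ in $\cP_{n+1}$ is isomorphic to $\cO_P$.
So at each step the obstruction lies in
$$H^1(P,\gamma^*\mathcal T).$$
This group is zero. Indeed, $\gamma^*\mathcal T$ is a quotient of some $\cO_P^m$, we have $H^1(P,\cO_P)=0$, and
$H^2$ of a coherent sheaf on $P$ vanishes because the fibres of $P$ over $V$ have dimension at most one.

By Grothendieck's existence theorem the morphisms $\cP_n\to\overline G$ come from a morphism $\tilde\gamma:\cP\to\overline G$.
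If $P=\Spec V$, all components of $\gamma^*D$ are vertical. Then $\tilde\gamma^*D$ agrees modulo every power of $u$ with a
sum of connected components of the $\cC_{V'}$. So it equals this sum and is supported on $\{z=0\}$. This gives (a).

It remains to prove the Claim. For $P=\Spec V$ or $P=\Pro^1_V$, take $\cP=\Spec\Lambda$ or $\cP=\Pro^1_\Lambda$.
The $\cC$ are then the connected components of $\{z=0\}$.

Suppose that $\cP$ is constructed for a surface $P$, and let $x\in P$ be a closed point. One or two vertical prime divisors pass through $x$.
Choose regular parameters $a,b$ of $P$ at $x$ which include their equations. Lift them to
$\tilde a,\tilde b\in\cO_{\cP,x}$, using the equations of the corresponding divisors $\cC$.
Then $\tilde a,\tilde b,u$ are regular parameters of $\cP$ at $x$. Put
$$Z=\Spec\widehat{\cO}_{\cP,x}/(\tilde a,\tilde b).$$
This is the spectrum of a complete discrete valuation ring with uniformizer $u$, whose residue field is finite over $V$.
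So $Z$ is finite over $\Lambda$. The morphism $Z\to\cP$ is a closed immersion, because it is one modulo $u$.
The ideal of $Z$ is generated by $\tilde a,\tilde b$ in a neighbourhood of $Z$.
If $x\in C$, then $Z\subset\cC$. If $x\notin C$, then $Z\cap\cC=\emptyset$, since $x$ is the only closed point of $Z$.
In particular, $Z$ lies in $\{z=0\}$.

Let $\cP'$ be the blow-up of $\cP$ along $Z$. It coincides with $\cP$ over $\Lambda_z$.
Since $\tilde a,\tilde b,u$ is a regular sequence, $u$ is not a zero divisor on $\cP'$, and the reduction of $\cP'$
modulo $u$ is the blow-up $P'$ of $P$ at $x$. As $P'$ is flat over $V$, the scheme $\cP'$ is flat over $\Lambda$.
The exceptional divisor $\mathcal E\subset\cP'$ lifts the exceptional curve of $P'$.
The strict transform of $C$ is lifted by the preimage of $\cC$ if $x\notin C$, and by this preimage minus $\mathcal E$ if $x\in C$.
All these divisors are supported on $\{z=0\}$. The Claim follows by induction on the number of blow-ups.
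\end{proof}

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor1}}
\begin{proof}[Proof of Theorem \ref{thm2}]
If $R$ contains a field, it is geometrically regular over the prime field. Take this field for $V$.
Then $R_\eta=K$, and Theorem \ref{rel} gives the result.

Otherwise $K$ has characteristic zero. Let $V$ be the semi-localization of the given Dedekind domain at the preimages of the maximal ideals of $R$.
The map in question is the composite
$$G(R)/\cR\longrightarrow G(R_\eta)/\cR\longrightarrow G(K)/\cR .$$
The first arrow is an isomorphism by Theorem \ref{rel}. The second is an isomorphism by Theorem \ref{ded},
applied to the semi-local Dedekind domain $R_\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
First we recall why $G(k)/\cR\to G(k(t))/\cR$ is an isomorphism. Put $B=k[t]_{(t)}$.
For $g\in G(B)$ the path $g(st)\in G(B\la s\ra)$ joins $g(0)$ and $g$.
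So $G(k)/\cR=G(B)/\cR$, and Theorem \ref{thm2} identifies the latter group with $G(k(t))/\cR$.

Now let $d=\dim R>0$. Let $W\subset K$ be the local ring at the generic point of the exceptional divisor of the blow-up of
the closed point of $\Spec R$. It is a discrete valuation ring with residue field $k(t_1,\dots,t_{d-1})$.
By Theorem \ref{thm2} for $W$, we may form the composite
$$G(K)/\cR\cong G(W)/\cR\longrightarrow G(k(t_1,\dots,t_{d-1}))/\cR\cong G(k)/\cR .$$
On $G(R)$ it is induced by the reduction map.
\end{proof}

\end{document}
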